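\documentclass[1p]{elsarticle}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newproof{pf}{Proof}
\newcommand{\nsd}{\chi''_{\Sigma}}
\newcommand{\ZM}{\mathbb{Z}_{2M}}

\begin{document}
\title{A constant additive bound for neighbour sum distinguishing total colourings of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a graph of maximum degree $\Delta$. A proper total colouring of $G$ with colours from $\{1,\ldots,k\}$ is \emph{neighbour sum distinguishing} if no two adjacent vertices have the same sum of their own colour and the colours of their incident edges. The least such $k$ is denoted by $\nsd(G)$. Pil\'sniak and Wo\'zniak conjectured that $\nsd(G)\le\Delta+3$, while the best general bound so far has been $\Delta+O(\sqrt{\Delta})$. We prove that $\nsd(G)\le\Delta+29$ for large $\Delta$. This confirms Przyby{\l}o's conjecture that $\nsd(G)-\Delta$ is bounded by an absolute constant. First, a short deterministic argument shows that every graph has total chromatic number at most $\Delta+15$, which improves the bound $\Delta+10^{26}$ of Molloy and Reed. We then show by a probabilistic construction that, for large $\Delta$, $14$ further colours suffice to distinguish the sums.
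\end{abstract}

\maketitle

\section{Introduction}

\subsection{Origins}
No simple graph on two or more vertices has pairwise distinct degrees, but the degrees can often be made distinct by weighting the edges. The study of such weightings began with the \emph{irregularity strength} of Chartrand et al.~\cite{Chartrand}. Karo\'nski, {\L}uczak and Thomason~\cite{KLT} asked only for adjacent vertices to be distinguished. Their 1--2--3 Conjecture was proved by Keusch~\cite{Keusch}, after Kalkowski, Karo\'nski and Pfender~\cite{KKP} had shown that five weights suffice.

If the weights must form a proper colouring, at least $\Delta$ of them are needed, and the question is how many more. When neighbours need only have different \emph{sets} of incident colours, the excess is bounded. For edge colourings this was proved by Hatami~\cite{Hatami}, whose constant was improved by Joret and Lochet~\cite{JL}. For total colourings it is due to Coker and Johannson~\cite{CJ}. For \emph{sums}, only bounds with an unbounded excess have been known.

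\subsection{Total Colouring Conjecture}
All graphs here are finite and simple. A \emph{proper total colouring} of $G=(V,E)$ gives distinct colours to any two adjacent or incident elements of $V\cup E$. The least number of colours it requires is $\chi''(G)$. Behzad~\cite{Behzad} and Vizing~\cite{Vizing68} proposed the following.
\begin{conjecture}[The Total Colouring Conjecture]\label{TCC}
Every graph $G$ of maximum degree $\Delta$ satisfies $\chi''(G)\le\Delta+2$.
\end{conjecture}
Much is known for dense graphs, see~\cite{CFS,DMS}. To our knowledge, the best general bound is the following one.
\begin{theorem}[Molloy and Reed~\cite{MR}]\label{MRth}
If $\Delta$ is sufficiently large, then $\chi''(G)\le\Delta+10^{26}$.
\end{theorem}
Its authors remark that a more careful analysis would give a constant of about $500$. We shall not use Theorem~\ref{MRth}. Instead we prove that $\chi''(G)\le\Delta+15$ for all graphs.

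\subsection{Main Objective and Tools}
Write $[n]=\{1,\ldots,n\}$. For a proper total colouring $c:V\cup E\to[k]$, the \emph{weighted degree} of a vertex $v$ is
$$s(v)=c(v)+\sum_{u\in N(v)}c(uv).$$
Let $\nsd(G)$ be the least $k$ for which some such $c$ has $s(u)\ne s(v)$ for all $uv\in E$.
\begin{conjecture}[Pil\'sniak and Wo\'zniak~\cite{PW}]\label{PWcon}
Every graph $G$ satisfies $\nsd(G)\le\Delta+3$.
\end{conjecture}
Przyby{\l}o~\cite{P15} proved that $\nsd(G)\le\Delta+139\Delta^{5/6}\ln^{1/6}\Delta$ for large $\Delta$; see also Loeb, Przyby{\l}o and Tang~\cite{LPT}. He later improved this to $\Delta+95\sqrt{\Delta}$~\cite{P19}, which is the best previous bound we know of. In~\cite{P15} he also posed the following relaxation of Conjecture~\ref{PWcon}.
\begin{conjecture}[\cite{P15}]\label{Pcon}
For some absolute constant $C$, all graphs $G$ satisfy $\nsd(G)\le\Delta+C$.
\end{conjecture}
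We prove Conjecture~\ref{Pcon}, with $C=29$ for large $\Delta$; see Theorem~\ref{main}. Conjecture~\ref{PWcon} itself remains open.

We use Vizing's theorem~\cite{Vizing64} that the edges of $G$ can be properly coloured with $\Delta+1$ colours. We also use Hall's theorem in the following form: if, for some $t>0$, a bipartite graph has all degrees at least $t$ on one side and at most $t$ on the other, then it has a matching covering the first side. Our probabilistic tools are standard, see~\cite{AS,BLM}.
\begin{theorem}[\textbf{The Local Lemma}]
Suppose that each of finitely many events has probability at most $p$ and is mutually independent of all but at most $r$ of the others. If $ep(r+1)\le1$, then with positive probability none of them occurs.
\end{theorem}
\begin{theorem}[\textbf{Bernstein's Inequality}]
Let $X$ be a sum of independent real random variables, each of mean $0$ and absolute value at most $1$, and let $\mathrm{Var}(X)\le\sigma^2$. Then $\mathbf{Pr}(|X|>t)\le2e^{-t^2/(3\sigma^2)}$ for $0<t\le\sigma^2$.
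\end{theorem}
Asymptotic notation refers to $\Delta\to\infty$ and is uniform in everything else. A probability is \emph{negligible} if it is $e^{-\Omega(\ln^2\Delta)}$. Thus if $\sigma\ge\ln\Delta$ above, then $|X|>\sigma\ln\Delta$ has negligible probability. A union of $\Delta^{O(1)}$ events of negligible probability again has negligible probability.

\section{General Proof Idea}
To obtain a proper total colouring we follow the outline of Molloy and Reed~\cite{MR}. We fix a proper edge colouring with $\Delta+1$ colours, colour the vertices properly from the same palette, and give new colours to the \emph{rejected} edges, those which share a colour with one of their ends. The task is to keep the degrees of the rejected subgraph bounded. We do this by local changes of the vertex colouring. Every vertex can be recoloured in many ways if one of its neighbours may be recoloured too, and no vertex--colour pair occurs in many of these changes. We organise the changes by Haxell's alternating tree method~\cite{Haxell}. For complete graphs, colour swaps were used to a similar end by Cameron and Wanless~\cite{CW}, in the language of Latin squares.

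To distinguish the sums we move a subgraph of bounded degree to new colours, as is done for sets in~\cite{CJ,Hatami}. Some new colours lie below the old palette and some above it. By recolouring one edge, a vertex $v$ can then reach $2d(v)$ different sums, while its neighbours occupy at most $d(v)$. However, this also changes the sum at the other end of the edge.

We therefore split the vertices randomly into levels, treat the levels in order, and let each vertex use only edges to the next level. These edges form a sparse random sample, so all the sums they offer might be occupied. A Fourier estimate shows that this can happen for only a few values of the current sum, and recolouring one more edge allows us to avoid these values.

Vertices of the last level use private edges to a sparse set of early vertices. Each of these early vertices reserves up to five possible sums in advance. Reserving several sums for a vertex is an idea from~\cite{KKP}, used for the present problem in~\cite{P19}. Vertices of small degree are handled at the end by changing their own colours, as in~\cite{P15}.

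\section{Main Combinatorial Lemma}
\begin{lemma}\label{comb}
Let $G=(V,E)$ have maximum degree $\Delta\ge1$. Let $\mathcal K$ be a family of pairwise disjoint subsets of $V\times[\Delta+1]$, called classes, each of size at most $\Delta$. Then there is a proper colouring $f:V\to[\Delta+1]$ such that every class contains at most $13$ of the pairs $(v,f(v))$.
\end{lemma}
\begin{pf}
We identify a colouring $f$ with its set of pairs $(v,f(v))$. Two pairs \emph{clash} if they have the same colour and adjacent vertices. Let $f$ be proper. A \emph{move} for $f$ is a set $\mu$ of one or two pairs, with distinct vertices, such that the colouring $f^\mu$ obtained by recolouring these vertices as prescribed by $\mu$ is proper. We need the following observation.
\begin{itemize}
\item[$(*)$] If $\mu,\nu$ are moves for $f$ and no pair of $\mu$ clashes with a pair of $\nu$, then $\mu$ is a move for $f^\nu$.
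\end{itemize}
Indeed, any two pairs of $(f^\nu)^\mu$ either both lie in $f^\mu$, or both lie in $f^\nu$, or lie one in $\mu$ and one in $\nu$.

\medskip\noindent\emph{A supply of moves.}
Fix a proper colouring $f$. Call a colour $\beta\ne f(v)$ \emph{free}, \emph{single} or \emph{repeated} at $v$ if it appears on no neighbour, one neighbour or at least two neighbours of $v$, respectively. Let $n_0,n_1,n_2$ be the numbers of such colours, so that $n_0+n_1+n_2=\Delta$. The number of neighbours whose colours are repeated at $v$ is at least $2n_2$ and at most $\Delta-n_1=n_0+n_2$. Hence $n_2\le n_0$. It follows that $2n_0+n_1\ge\Delta$, and that there is a map $g_v$ from these neighbours to the colours free at $v$ which takes each value at most twice.

For every vertex $v$ we list the following \emph{moves at $v$}.
\begin{itemize}
\item For each $\beta$ free at $v$, the move $\{(v,\beta)\}$, with weight $2$.
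\item For each $\beta$ single at $v$, appearing on the neighbour $u$, the move $\{(v,\beta),(u,\gamma)\}$, with weight $1$. Here $\gamma=f(v)$ if $f(v)$ is single at $u$, and $\gamma=g_u(v)$ if $f(v)$ is repeated at $u$.
\end{itemize}
Each of these is clearly a move for $f$. A set listed at two vertices is counted twice. A given pair $(u,\gamma)$ is the first pair of at most one listed move. It is the second pair of at most two listed moves if $\gamma$ is free at $u$, and of at most one otherwise. Therefore:
\begin{itemize}
\item[$(**)$] The moves at any vertex have total weight at least $\Delta$, and the listed moves containing any given pair have total weight at most $4$.
\end{itemize}

\noindent\emph{An extremal configuration.}
Consider a proper colouring $f:V\to[\Delta+1]$ and a sequence $\mu_1,\ldots,\mu_t$ of moves for $f$, where $0\le t\le|\mathcal K|$. For $0\le i\le t$ and $K\in\mathcal K$, put
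$$\lambda_i(K)=|K\cap f|+\sum_{j=1}^{i}|K\cap\mu_j|,\qquad x_i(K)=\max\{\lambda_i(K)-13,\,0\}.$$
Let $e_i=\sum_K x_i(K)$ and $Y_i=\{K:x_i(K)>0\}$, so that $Y_0\subseteq\cdots\subseteq Y_t$. We call $(f;\mu_1,\ldots,\mu_t)$ a \emph{configuration} if for every $i\in[t]$:
\begin{itemize}
\item[(a)] no pair of $\mu_i$ clashes with a pair of $\mu_1\cup\cdots\cup\mu_{i-1}$;
\item[(b)] no pair of $\mu_i$ lies in a class from $Y_{i-1}$;
\item[(c)] $\mu_i$ involves a vertex $v$ such that $(v,f(v))$ lies in a class from $Y_{i-1}$.
\end{itemize}
Any proper colouring is a configuration with $t=0$. Choose a configuration whose \emph{signature} $(e_0,\ldots,e_t,\infty)$ is lexicographically least. We must show that $Y_0=\emptyset$, so suppose otherwise.

We claim that $Y_{j-1}\ne Y_j$ for all $j\in[t]$. Suppose that $Y_{j-1}=Y_j$. Put $f'=f^{\mu_j}$, and let primed symbols refer to $(f';\mu_1,\ldots,\mu_{j-1})$. By (a) and $(*)$, these are moves for $f'$. Let $i<j$. If a class $K$ meets $\mu_j$, then $K\notin Y_j$ by (b), so
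$$\lambda'_i(K)\le\lambda_i(K)+|K\cap\mu_j|\le\lambda_j(K)\le13.$$
If $K$ does not meet $\mu_j$, then $\lambda'_i(K)\le\lambda_i(K)$, and the inequality is strict when $K$ contains $(v,f(v))$ for a vertex $v$ involved in $\mu_j$. Thus $x'_i(K)\le x_i(K)$ for every $K$. Moreover, no class from $Y_i$ meets $\mu_j$. Hence $e'_i<e_i$ whenever $\mu_j$ involves a vertex $v$ with $(v,f(v))$ in a class from $Y_i$. By (c), this happens for $i=j-1$.

Let $h\le j-1$ be the least index with $e'_h<e_h$. For every $i<h$ we then have $Y'_i=Y_i$, and $f'(v)=f(v)$ whenever $(v,f(v))$ lies in a class from $Y_i$. So $(f';\mu_1,\ldots,\mu_h)$ satisfies (a)--(c) and has a smaller signature. This contradiction proves the claim.

\medskip\noindent\emph{Extending the configuration.}
Put $Y=Y_t$. By the claim, $|Y|\ge t+1$, and in particular $t<|\mathcal K|$. Let $R$ be the set of vertices $v$ with $(v,f(v))$ in a class from $Y$. Each class $K\in Y$ has $\lambda_t(K)\ge14$, and the moves $\mu_1,\ldots,\mu_t$ contain at most $2t$ pairs in total. Hence $|R|\ge14|Y|-2t$.

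Call a pair \emph{forbidden} if it lies in a class from $Y$ or clashes with a pair of some $\mu_i$. There are at most $\Delta(|Y|+2t)$ forbidden pairs. Since $|Y|>t$, we have
$$\Delta|R|\ge\Delta(14|Y|-2t)>4\Delta(|Y|+2t).$$
By $(**)$, some move at a vertex of $R$ contains no forbidden pair. Appending it as $\mu_{t+1}$ gives a configuration with a smaller signature, because $e_{t+1}<\infty$. This is a contradiction.\qed
\end{pf}

\section{Main Probabilistic Lemma}\label{probsec}
Throughout this section $\Delta$ is large, $M\le2\Delta$ is an integer, and $c_0:E\to[M]$ is a proper edge colouring of $G$. For $v\in V$, $U\subseteq N(v)$ and $j\in[7]$, let
$$D_j(v,U)=\{\,j+\varepsilon M-c_0(vu):u\in U,\ \varepsilon\in\{0,1\}\,\}\subseteq\ZM.$$
These are the changes of $s(v)$, modulo $2M$, caused by recolouring one edge from $v$ to $U$ with $j$ or $j+M$. The colours at $v$ are distinct modulo $M$, so these $2|U|$ residues are distinct.

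We call $U\subseteq N(v)$ a \emph{$q$-sample at $v$} if every $\omega\in\mathbb C$ with $\omega^{2M}=1$ satisfies
\begin{equation}\label{sample}
\Bigl|\sum_{u\in U}\omega^{c_0(vu)}-q\sum_{u\in N(v)}\omega^{c_0(vu)}\Bigr|\le3\sqrt{q\Delta}\,\ln\Delta.
\end{equation}
We shall always have $q\Delta\ge\Delta^{1/3}$. Taking $\omega=1$ then gives $|U|=q\,d(v)+o(q\Delta)$.

The next lemma is the usual Fourier argument for expander mixing in Cayley graphs.

\begin{lemma}\label{fourier}
Let $U$ be a $q$-sample at $v$, let $j\in[7]$ and let $F\subseteq\ZM$. Call $x\in\ZM$ \emph{exceptional} for $(U,j,F)$ if
$$|(x+D_j(v,U))\cap F|>q|F|+\frac{q\Delta}{\ln\Delta}.$$
Then at most $36|F|\ln^4\Delta/(q\Delta)$ residues are exceptional.
\end{lemma}
\begin{pf}
Put $g=\mathbf 1_{D_j(v,U)}-q\mathbf 1_{D_j(v,N(v))}$ and $h(x)=\sum_z g(z)\mathbf 1_F(x+z)$. Write $\hat g(\omega)=\sum_zg(z)\omega^z$. Then $\hat g(\omega)$ equals $\omega^j(1+\omega^M)$ times the conjugate of the difference in~(\ref{sample}), so $|\hat g(\omega)|\le6\sqrt{q\Delta}\ln\Delta$. Since $\hat h(\omega)=\hat g(\omega^{-1})\widehat{\mathbf 1_F}(\omega)$, Parseval's identity gives
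$$\sum_x h(x)^2\le36\,q\Delta|F|\ln^2\Delta.$$
Every exceptional $x$ has $h(x)>q\Delta/\ln\Delta$, and the bound follows.\qed
\end{pf}

We record a consequence. Suppose that $|F|\le d(v)+9\Delta/\ln\Delta$ and that $x$ is not exceptional for $(U,j,F)$. Then
\begin{equation}\label{many}
|(x+D_j(v,U))\setminus F|\ge2|U|-q|F|-\frac{q\Delta}{\ln\Delta}\ge q\,d(v)-o(q\Delta).
\end{equation}

Set $L=\lceil\Delta^{2/5}\rceil$ and $L_0=\lfloor L/\ln\Delta\rfloor$.

\begin{lemma}\label{prob}
For sufficiently large $\Delta$ there exist:
\begin{itemize}
\item a partition of $V$ into levels $V_1,\ldots,V_L$, and a set $Z\subseteq V_1\cup\cdots\cup V_{L_0}$;
\item for every $v\in V$, a partition of $[7]$ into $\{a(v)\}$, $\{b(v)\}$ and two possibly empty sets $A(v)$, $B(v)$;
\item pairwise disjoint sets $T(w)\subseteq Z\cap N(w)$, for $w\in V_L$, such that $\{a(z),b(z)\}\cap\{a(w),b(w)\}=\emptyset$ whenever $z\in T(w)$;
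\end{itemize}
with the following properties.
\begin{itemize}
\item[(I)] For all $i\in[L]$ and $j\in[7]$, every vertex has at most $(\frac17+o(1))\Delta/L$ neighbours $u\in V_i$ with $a(u)=j$. The same holds with $b$ in place of $a$.
\item[(II)] For every $v\in V_i$ with $i<L$, the sets
\begin{align*}
U_a(v)&=\{y\in (N(v)\cap V_{i+1})\setminus Z:\ a(v)\in A(y)\},\\
U_b(v)&=\{y\in (N(v)\cap V_{i+1})\setminus Z:\ b(v)\in B(y)\}
\end{align*}
are $q$-samples at $v$, with $q=(\frac5{21}+o(1))/L$ and $q=(\frac{10}{21}+o(1))/L$, respectively.
\item[(III)] For every $w\in V_L$, the set $T(w)$ is a $q$-sample at $w$ with $q\Delta=\Theta(\Delta^{2/5}/\ln^2\Delta)$.
\end{itemize}
\end{lemma}
By (I), every vertex has at most $2\Delta/L$ neighbours in each level. In particular, it has at most $2\Delta/\ln\Delta$ neighbours in $V_1\cup\cdots\cup V_{L_0}$.

\begin{pf}
Let $m=\lceil2\Delta/L\rceil$ and fix a linear order on $V$. Every vertex $v$ makes the following choices, all independently.
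\begin{itemize}
\item It chooses its level uniformly from $[L]$, and a number $\iota(v)$ uniformly from $[m]$.
\item It chooses distinct $a(v),b(v)\in[7]$ uniformly, and puts each of the other five elements in $A(v)$ with probability $\frac13$ and in $B(v)$ otherwise.
\item It marks itself with probability $1/\ln\Delta$.
\end{itemize}
Let $Z$ consist of the marked vertices of $V_1\cup\cdots\cup V_{L_0}$. Put $z\in Z$ into $T(w)$ if $w$ is the $\iota(z)$-th neighbour of $z$ in $V_L$ and $\{a(z),b(z)\}\cap\{a(w),b(w)\}=\emptyset$. The sets $T(w)$ are pairwise disjoint.

Each count in (I) is binomial with mean at most $\Delta/(7L)$. So the probability that some count at a given vertex exceeds $\Delta/(7L)+\sqrt{\Delta/L}\,\ln\Delta$ is negligible.

Next, suppose that a random set $U$ contains each neighbour of $v$ independently with probability $q$. Apply Bernstein's Inequality with $\sigma^2=q\Delta$ to the real and imaginary parts of the difference in~(\ref{sample}), for each of the $2M$ values of $\omega$. Except with negligible probability, (\ref{sample}) holds even with $2$ in place of $3$.

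Conditionally on the choices of $v$, this applies to $U_a(v)$ with $q=\frac57\cdot\frac13\cdot\frac{\kappa}{L}$ and to $U_b(v)$ with $q=\frac57\cdot\frac23\cdot\frac{\kappa}{L}$. Here $\kappa=1-1/\ln\Delta$ if $i+1\le L_0$, and $\kappa=1$ otherwise. Hence (II) fails at $v$ with negligible probability.

For (III), condition on the set $V_L$ and on the choices of $w\in V_L$. Suppose that $w$ and each of its neighbours have at most $m$ neighbours in $V_L$. Then the neighbours of $w$ outside $V_L$ belong to $T(w)$ independently, each with probability
$$q=\frac{L_0}{L-1}\cdot\frac1{\ln\Delta}\cdot\frac{10}{21}\cdot\frac1m,$$
and $q\Delta=\Theta(\Delta^{2/5}/\ln^2\Delta)$. The neighbours of $w$ in $V_L$ change the difference in~(\ref{sample}) by at most $qm\le1$. So the probability that the supposition holds but (III) fails at $w$ is negligible.

For each vertex, take the union of the bad events just described. It has negligible probability and is determined by the choices made within distance $2$ of that vertex. It is therefore mutually independent of all but $O(\Delta^4)$ other such events. By the Local Lemma we can avoid them all. Then (I) and (II) hold. Since (I) implies the supposition in the previous paragraph, (III) holds too.\qed
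\end{pf}

\section{Main Result}
\begin{theorem}\label{main}
Let $G$ be a graph of maximum degree $\Delta$.
\begin{itemize}
\item[(i)] For every $\Delta$, we have $\chi''(G)\le\Delta+15$.
\item[(ii)] If $\Delta$ is sufficiently large, then $\nsd(G)\le\chi''(G)+14$, and hence
$$\nsd(G)\le\Delta+29.$$
\end{itemize}
\end{theorem}
Every graph satisfies $\nsd(G)\le3\Delta+1$. To see this, colour the edges by Vizing's theorem and then colour the vertices greedily, each avoiding at most $3\Delta$ values. This covers bounded $\Delta$, so we obtain the following.
\begin{corollary}
Conjecture~\ref{Pcon} is true.
\end{corollary}

\section{Proof of the Main Result}

\subsection{Making the Total Colouring Proper}
We prove (i), and may assume that $\Delta\ge1$. Let $\phi:E\to[\Delta+1]$ be a proper edge colouring. The classes
$$K_y=\{(v,\phi(vy)):v\in N(y)\},\qquad y\in V,$$
are pairwise disjoint and have size at most $\Delta$. Let $f$ be the vertex colouring given by Lemma~\ref{comb}.

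Whenever $\phi(vy)=f(v)$, reject the edge $vy$ and orient it from $v$ to $y$. As $f$ is proper, no edge gets both orientations. Every vertex has out-degree at most $1$, and the in-degree of $y$ is $|K_y\cap f|\le13$. So the rejected edges form a graph of maximum degree at most $14$ in which every component has at most one cycle.

This graph has a proper edge colouring with $14$ colours. In each component, colour the cycle (if there is one) with at most three colours. Then colour the remaining edges outwards, so that each has an end not yet incident with a coloured edge. Each of them meets at most $13$ coloured edges when its turn comes.

Use $14$ new colours on the rejected edges in this way, $\phi$ on the other edges, and $f$ on the vertices. The result is a proper total colouring with $\Delta+15$ colours.

\subsection{Rules of Recolouring}\label{rules}
We turn to (ii). Let $M=\chi''(G)+7$, so that $M\le2\Delta$ by (i). Start with a proper total colouring $c_0:V\cup E\to\{8,\ldots,M\}$. The $14$ \emph{new colours} are $j$ and $j+M$ for $j\in[7]$, and we call $j$ their \emph{index}. Apply Lemma~\ref{prob} to the restriction of $c_0$ to $E$.

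Call a vertex \emph{large} if its degree is at least $\Delta/3$, and \emph{small} otherwise. Until Section~\ref{small}, $s(v)$ denotes the current weighted degree of $v$ modulo $2M$.

We recolour edges in $L$ stages.
\begin{itemize}
\item In stage $i<L$, every large $v\in V_i$ recolours two distinct edges. One goes to $U_a(v)$ and gets a colour of index $a(v)$. The other goes to $U_b(v)$ and gets a colour of index $b(v)$. No vertex of $V_{i+1}$ may receive two edges with the same new colour.
\item In stage $L$, every large $w\in V_L$ recolours three distinct edges to $T(w)$. They get the colours $a(w)$, $a(w)+M$, and one colour of index $b(w)$.
\end{itemize}
No edge is recoloured twice, since the edges of the last stage do not join consecutive levels.

These rules keep the colouring proper. The edges recoloured by a vertex $v$ itself have distinct colours with indices in $\{a(v),b(v)\}$. If $v\notin Z$, the edges recoloured by its neighbours have distinct colours with indices in $A(v)\cup B(v)$. If $v\in Z$, there is at most one such edge, and its index lies outside $\{a(v),b(v)\}$.

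For $z\in T(w)$, put
$$H(z)=\{0\}\cup D_{a(w)}(w,\{z\})\cup D_{b(w)}(w,\{z\}).$$
For all other vertices $v$, put $H(v)=\{0\}$. Thus $|H(v)|\le5$ always, and $|H(v)|=1$ outside $Z$.

Once a large vertex $v$ has recoloured its edges, it \emph{reserves} the set $S(v)=s(v)+H(v)$. Afterwards $s(v)$ can change only through the edge $vw$ with $v\in T(w)$, so it stays in $S(v)$. We shall ensure that
\begin{equation}\label{goal}
S(u)\cap S(v)=\emptyset\quad\text{for all adjacent large vertices }u,v.
\end{equation}

\subsection{Adjustment of Weighted Degrees in Levels $1,\ldots,L-1$}
Consider stage $i<L$, and let $W$ be the set of large vertices in $V_i$. In this subsection $s(v)$ is the value at the start of the stage.

A \emph{proposal of type $a$} of $v\in W$ is a pair $(y,\gamma)$ with $y\in U_a(v)$ and $\gamma\in\{a(v),a(v)+M\}$. Its \emph{shift} is $\gamma-c_0(vy)$, and we say that it occupies the \emph{slot} $(y,\gamma)$. Proposals of type $b$ are defined in the same way. Proposals of different vertices are regarded as different objects, even if they occupy the same slot.

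Since $A(y)\cap B(y)=\emptyset$, all proposals in one slot have the same type. By (I), a slot has at most $(\frac17+o(1))\Delta/L$ proposals. By (II), a vertex has at most $(\frac{10}7+o(1))\Delta/L$ proposals.

Keep each proposal independently with probability $\Delta^{-1/2}$, and put $\rho=\Delta^{1/2}/L=\Theta(\Delta^{1/10})$. For $v\in W$, let $P(v)$ be the set of residues $s(v)+\alpha+\beta+\eta$, where $\alpha$ and $\beta$ are shifts of kept proposals of $v$ of types $a$ and $b$, and $\eta\in H(v)$. Define
$$F(v)=\Bigl(\bigcup_{u}S(u)\ \cup\bigcup_{u\in N(v)\cap W}P(u)\Bigr)-H(v),$$
where the first union is over the large neighbours of $v$ in earlier levels, and $X-X'=\{x-x':x\in X,\ x'\in X'\}$.

Call a kept proposal of $v$ of type $a$, with shift $\alpha$, \emph{useful} if at least $0.15\rho$ kept proposals of $v$ of type $b$ have a shift $\beta$ with $s(v)+\alpha+\beta\notin F(v)$. Consider the following bad events.
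\begin{itemize}
\item[$(1^\circ)$] A given $v\in W$ has more than $2\rho$ kept proposals.
\item[$(2^\circ)$] A given slot has more than $0.15\rho-2$ kept proposals.
\item[$(3^\circ)$] A given $v\in W$ has $|F(v)|\le d(v)+9\Delta/\ln\Delta$ and fewer than $0.15\rho$ useful proposals.
\end{itemize}
As $\frac{10}7<2$ and $\frac17<0.15$, the first two have negligible probability.

For $(3^\circ)$, condition on the proposals kept by all vertices other than $v$. This determines $F(v)$, and we may assume that it satisfies the stated size bound. By Lemma~\ref{fourier} and (II), only $O(\Delta^{2/5}\ln^4\Delta)=o(\Delta/L)$ residues are exceptional for $(U_b(v),b(v),F(v))$. Call a proposal of $v$ of type $a$ \emph{fair} if its shift $\alpha$ makes $s(v)+\alpha$ non-exceptional. The shifts of these proposals are distinct and $d(v)\ge\Delta/3$, so the number of fair proposals is at least
$$2|U_a(v)|-o(\Delta/L)\ge\Bigl(\frac{10}{63}-o(1)\Bigr)\frac{\Delta}{L}.$$
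For each of them, (\ref{many}) gives at least $(\frac{10}{63}-o(1))\Delta/L$ proposals of type $b$ whose shifts $\beta$ satisfy $s(v)+\alpha+\beta\notin F(v)$. Now $\frac{10}{63}>0.15$. Hence, except with negligible probability, at least $0.15\rho$ fair proposals are kept and all the kept fair proposals are useful. So $(3^\circ)$ also has negligible probability.

Each bad event is determined by the proposals kept in the closed neighbourhood of one vertex. It is thus mutually independent of all but $O(\Delta^2)$ others. By the Local Lemma, we may fix an outcome in which no bad event occurs.

We check that the size bound in $(3^\circ)$ then holds for every $v\in W$. By $(1^\circ)$, each set $P(u)$ has at most $5\rho^2$ elements. So the sets $P(u)$ with $u\in N(v)\cap W$ have $O(\rho^2\Delta/L)=O(\Delta^{4/5})$ elements in total. If $v\notin Z$, then $H(v)=\{0\}$, and as $v$ has at most $2\Delta/\ln\Delta$ neighbours in $Z$,
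$$|F(v)|\le d(v)+\frac{8\Delta}{\ln\Delta}+O(\Delta^{4/5})\le d(v)+\frac{9\Delta}{\ln\Delta}.$$
If $v\in Z$, then $v$ has at most $2\Delta/\ln\Delta$ neighbours in earlier levels, so
$$|F(v)|\le\frac{50\Delta}{\ln\Delta}+O(\Delta^{4/5})\le d(v).$$
Consequently, every $v\in W$ has at least $0.15\rho$ useful proposals.

The useful proposals of a vertex occupy distinct slots, and each slot has at most $0.15\rho-2$ kept proposals. By Hall's theorem we can choose one useful proposal for every $v\in W$, all in distinct slots. Let $\alpha_v$ be its shift.

Each $v\in W$ now has at least $0.15\rho-2$ kept proposals of type $b$ which use a different edge and whose shift $\beta$ satisfies $s(v)+\alpha_v+\beta\notin F(v)$. By Hall's theorem again, we can choose one of these for every $v\in W$, all in distinct slots. Let $\beta_v$ be its shift.

Carry out all the chosen proposals. This obeys the rules of Section~\ref{rules}, and
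$$S(v)=s(v)+\alpha_v+\beta_v+H(v)\subseteq P(v).$$
By the definition of $F(v)$, the set $S(v)$ is disjoint from $S(u)$ for every large neighbour $u$ in an earlier level. It is also disjoint from $P(u)\supseteq S(u)$ for every neighbour $u\in W$. So~(\ref{goal}) holds for all vertices treated so far.

\subsection{Adjustment of Weighted Degrees in the Last Level}
We treat the large vertices $w\in V_L$ one at a time. Recolouring edges from $w$ to $T(w)$ does not affect any other vertex of $V_L$. Let $F$ be the union of the sets reserved so far by the neighbours of $w$. Then $|F|\le d(w)+8\Delta/\ln\Delta$.

Write $T=T(w)$ and $a=a(w)$. Take $q$ from (III) and put $\tau=q\Delta$. Then $\tau=\Theta(\Delta^{2/5}/\ln^2\Delta)$ and $|T|\ge\tau/4$. Let
$$X=\{(a-c_0(wz_1))+(a+M-c_0(wz_2)):\ z_1,z_2\in T,\ z_1\ne z_2\}\subseteq\ZM.$$
We claim that $|X|\ge\Delta^{3/4}$. Suppose not. Then each of the $|T|$ distinct residues $x=a-c_0(wz_1)$, with $z_1\in T$, satisfies
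$$|(x+D_a(w,T))\cap X|\ge|T|-1>q|X|+\frac{\tau}{\ln\Delta}.$$
So all of them are exceptional for $(T,a,X)$. Lemma~\ref{fourier} then gives $|X|\ge\tau^2/(144\ln^4\Delta)>\Delta^{3/4}$, a contradiction.

By Lemma~\ref{fourier}, only $O(\Delta^{3/5}\ln^6\Delta)$ residues are exceptional for $(T,b(w),F)$. This is fewer than $|X|$. We can therefore recolour two distinct edges $wz_1,wz_2$, with $z_1,z_2\in T$, using $a$ and $a+M$, so that the resulting value $x$ of $s(w)$ is not exceptional for $(T,b(w),F)$.

By~(\ref{many}), more than four elements $\beta\in D_{b(w)}(w,T)$ satisfy $x+\beta\notin F$. One of them corresponds to an edge other than $wz_1$ and $wz_2$, and we recolour that edge accordingly. Then $S(w)=\{s(w)\}$ is disjoint from $F$. When all large vertices of $V_L$ have been treated, (\ref{goal}) holds in full.

\subsection{Vertices of Small Degree}\label{small}
We now have a proper total colouring with colours in $[M+7]$ in which adjacent large vertices have distinct weighted degrees, even modulo $2M$. From now on we regard weighted degrees as integers.

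Recolour the small vertices one by one. The new colour of $v$ must avoid the colours of its incident edges, the colours of its neighbours, and the values that would give $v$ the weighted degree of a neighbour. This excludes at most $3d(v)<\Delta$ colours, so a choice is available. No other weighted degree changes. The final colouring is proper and neighbour sum distinguishing, and its colours lie in $[M+7]=[\chi''(G)+14]$.\qed

\section{Final remarks}
Theorem~\ref{main} falls short of Conjecture~\ref{PWcon}: it gives $29$ in place of $3$, and only for large $\Delta$. That conjecture would imply $\chi''(G)\le\Delta+3$, which to our knowledge is also open. Any improvement of part (i) carries over to part (ii). In particular, Conjecture~\ref{TCC} would give $\nsd(G)\le\Delta+16$ for large $\Delta$.

Part of the constant $14$ is the price of allowing degrees as low as $\Delta/3$. For regular graphs four indices suffice in place of seven. The densities $\frac17$ and $\frac{10}{63}$ then become $\frac14$ and $\frac13$, and the same proof, with $0.3$ in place of $0.15$, gives $\nsd(G)\le\chi''(G)+8$ for large $\Delta$.

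Vertices with distinct weighted degrees have distinct sets of colours. So for large $\Delta$, Theorem~\ref{main} also bounds the adjacent vertex distinguishing total chromatic number, studied in~\cite{CJ}, by $\Delta+29$.

Our argument relies on colours that are unused at the outset and available on every edge. It therefore does not settle the list version of the problem raised in~\cite{P15}.

\begin{thebibliography}{99}
\bibitem{AS} N. Alon, J.H. Spencer, The Probabilistic Method, 4th ed., Wiley, 2016.
\bibitem{Behzad} M. Behzad, Graphs and their chromatic numbers, Ph.D. thesis, Michigan State University, 1965.
\bibitem{BLM} S. Boucheron, G. Lugosi, P. Massart, Concentration Inequalities, Oxford University Press, 2013.
\bibitem{CW} P.J. Cameron, I.M. Wanless, Covering radius for sets of permutations, Discrete Math. 293 (2005) 91--109.
\bibitem{Chartrand} G. Chartrand, M.S. Jacobson, J. Lehel, O.R. Oellermann, S. Ruiz, F. Saba, Irregular networks, Congr. Numer. 64 (1988) 197--210.
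\bibitem{CFS} G. Chen, F. Folz, S. Shan, A proof of the Conformability Conjecture, arXiv:2612.08238.
\bibitem{CJ} T. Coker, K. Johannson, The adjacent vertex distinguishing total chromatic number, Discrete Math. 312 (2012) 2741--2750.
\bibitem{DMS} A. Dalal, J. McDonald, S. Shan, Total coloring graphs with large maximum degree, J. Graph Theory 110 (2025) 249--262.
\bibitem{Hatami} H. Hatami, $\Delta+300$ is a bound on the adjacent vertex distinguishing edge chromatic number, J. Combin. Theory Ser. B 95 (2005) 246--256.
\bibitem{Haxell} P.E. Haxell, A condition for matchability in hypergraphs, Graphs Combin. 11 (1995) 245--248.
\bibitem{JL} G. Joret, W. Lochet, Progress on the adjacent vertex distinguishing edge coloring conjecture, SIAM J. Discrete Math. 34 (2020) 2221--2238.
\bibitem{KKP} M. Kalkowski, M. Karo\'nski, F. Pfender, Vertex-coloring edge-weightings: towards the 1-2-3-conjecture, J. Combin. Theory Ser. B 100 (2010) 347--349.
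\bibitem{KLT} M. Karo\'nski, T. {\L}uczak, A. Thomason, Edge weights and vertex colours, J. Combin. Theory Ser. B 91 (2004) 151--157.
\bibitem{Keusch} R. Keusch, A solution to the 1-2-3 conjecture, J. Combin. Theory Ser. B 166 (2024) 183--202.
\bibitem{LPT} S. Loeb, J. Przyby{\l}o, Y. Tang, Asymptotically optimal neighbor sum distinguishing total colorings of graphs, Discrete Math. 340 (2017) 58--62.
\bibitem{MR} M. Molloy, B. Reed, A bound on the total chromatic number, Combinatorica 18 (1998) 241--280.
\bibitem{PW} M. Pil\'sniak, M. Wo\'zniak, On the total-neighbor-distinguishing index by sums, Graphs Combin. 31 (2015) 771--782.
\bibitem{P15} J. Przyby{\l}o, Asymptotically optimal neighbour sum distinguishing total colourings of graphs, arXiv:1508.01062.
\bibitem{P19} J. Przyby{\l}o, A note on asymptotically optimal neighbour sum distinguishing colourings, European J. Combin. 77 (2019) 49--56; arXiv:1703.00406.
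\bibitem{Vizing64} V.G. Vizing, On an estimate of the chromatic class of a $p$-graph, Diskret. Analiz 3 (1964) 25--30.
\bibitem{Vizing68} V.G. Vizing, Some unsolved problems in graph theory, Uspekhi Mat. Nauk 23 (1968) 117--134.
\end{thebibliography}

\end{document}
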